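\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{assumption}{Assumption}
\numberwithin{equation}{section}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ed}{\mathsf{E}}
\newcommand{\Fa}{\mathsf{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hs}{\mathcal{H}}

\begin{document}
\title{Ferromagnetic Order in Plane Rotator Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Equilibrium states of the Edwards--Anderson model with plane rotator (XY)
spins on $\Z^d$, $d\geq 3$, are considered. The nearest neighbour couplings
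are independent. Each of them is close to $1$, except with probability $p$,
in which case it may have either sign. It is proved that, for every
$\varepsilon>0$ and all small $p$, the model has ferromagnetic long-range
order and a continuum of extremal Gibbs measures at all temperatures between
$p^{1-\varepsilon}$ and a constant. The result covers the $\pm J$ model and
Gaussian couplings with a large mean. No use is made of reflection
positivity, Ginibre's inequality or Nishimori's identities.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

The standard description of a magnet with competing exchange interactions is
the Edwards--Anderson model \cite{EA}, in which the couplings are
independent random variables of both signs. The first question about its
phase diagram is whether ferromagnetism survives a small concentration $p$
of antiferromagnetic bonds. For Ising spins, this was answered in the
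affirmative in the 1980s by contour methods, see \cite{ARS,HM,CCF}. For
spins with a continuous symmetry, such methods are not available, and the
known proofs of ordering in $d\geq3$ rest on special structure. Infrared
bounds \cite{FSS} require reflection positivity. The expansions of
\cite{FS82,KK} and the renormalization group of \cite{Bal} were developed for
homogeneous models.

Two kinds of disordered rotators have been treated so far: (a) ferromagnetic
ones, where the inequalities of Ginibre \cite{Gin} and Wells give order on
every supercritical percolation cluster \cite{DG}, see also \cite{DM,Pei} for
recent work; (b) those with random phases whose law is tuned to the
temperature so that the model lies on the Nishimori line \cite{GS}. Rotators
with couplings of both signs belong to neither class. For them the comparison
inequality of \cite{MMP} bounds the correlations from above only, and to our
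knowledge long-range order has not been proved for any $p>0$.

The difficulty has a physical origin \cite{Vil,VKHJ}. A strong
antiferromagnetic bond, or a group of weaker ones, cants the surrounding
spins in one of two opposite senses. The resulting two-valued variables
interact through the spin waves like dipoles, that is, by a potential which
changes sign and is not summable. At the typical distance $p^{-1/d}$ this
potential is of order $p$. At temperatures of that order the dipoles may
freeze, and the ferromagnet need not survive. In particular, approximate
calculations and simulations in \cite{Sca1,Sca2} indicate that strong
antiferromagnetic bonds, placed at random along one lattice direction, turn
it into a spiral below a temperature proportional to $p$. Our aim is to
prove that the ferromagnetic phase exists and extends down to this scale, up
to a factor $p^{-\varepsilon}$.

\subsection{Overview of the paper}

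We consider spins $e^{i\theta_x}$, $x\in\Z^d$, with the formal Hamiltonian
$-\sum_{e=\{x,x'\}}J_e\cos(\theta_x-\theta_{x'})$. The main result, Theorem
\ref{main}, is the bound
\[
\mathbb{E}\langle\cos(\theta_x-\theta_{x'})\rangle\geq
1-C_*/\beta-p\beta^{1+\varepsilon},
\]
valid at all large inverse temperatures $\beta$, uniformly in the volume and
in $x,x'$. Our assumptions allow for the oriented impurities just mentioned.
If the prediction of \cite{Sca1,Sca2} is correct, the exponent $1+\varepsilon$
therefore cannot be replaced by any number less than $1$. We do not prove
this, and we make no claim about temperatures of order $p$ and below, or
about spins with more than two components.

We lift the angle differences to real variables and condition on the set of
\emph{defects}: atypical couplings, large gradients and vortices. The
conditional measure is a mixture of log-concave measures, indexed by the
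internal states of the defects. The main observation is that integrating out
the field in a large neighbourhood of an isolated cluster of defects makes
the action uniformly convex again, for all values of the field outside. This
can be repeated on all scales. The resulting convexity gives both the order
away from the defects and a Peierls estimate which shows that the defects are
sparse.

Several ingredients are borrowed. Hierarchies of isolated clusters go back
to \cite{FS81,FI,Gacs}. Convexity was gained by partial integration, for
gradient fields at moderate $\beta$, in \cite{CDM}, and nonconvex weights were
treated as Gaussian mixtures in \cite{BK}. We also use the coupling of
Langevin dynamics from \cite{FuS} and Campanato's iteration, see \cite{Gia}.

Section \ref{S2} collects the facts about lattice forms and convex actions
that we need. The model and the result are presented in Section \ref{S3}. In
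Section \ref{S4}, Theorem \ref{main} is deduced from Lemmas \ref{order} and
\ref{cover}. Both rest on the restoration of convexity, Lemma \ref{step},
which is proved in Section \ref{S5}.

\section{Lattice forms and convex actions}\label{S2}

\subsection{Forms on a cube}

Let $\Lambda=\{1,\dots,L\}^d$, $d\geq3$, and let $\Ed$ and $\Fa$ be its sets
of edges and of two-dimensional faces, with the standard orientations. Edges
and faces are called \emph{cells}. A cell is \emph{based} at its lowest
corner, and all distances are $\ell^\infty$-distances between base points. A
set of cells is \emph{$R$-connected} if any two of its elements are joined
within it by steps of length at most $R$. By $\|\cdot\|$ we denote the
Euclidean norm, and also the operator norm.

Let $\nabla:\R^\Lambda\to\R^\Ed$ and $\rot:\R^\Ed\to\R^\Fa$ be the lattice
gradient and curl, and set $\G=\nabla\R^\Lambda=\ker\rot$. Subspaces of
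$\R^\Ed$ carry their Lebesgue measure. A form $q\in\Z^\Fa$ is \emph{closed}
if its oriented sum over the boundary of each three-dimensional unit cube
vanishes. The restrictions of a closed form to the $1$-connected components
of its support are closed as well. The following is a version of the lattice
Poincar\'e lemma, cf. \cite{FS82}.

\begin{lemma}\label{fill}
Let $q\in\Z^\Fa$ be closed, with $1$-connected support and $\|q\|_1=m$. Then
$q=\rot K$ for some $K\in\Z^\Ed$ supported within distance $10m$ of the
support of $q$ and such that $\|K\|_1\leq C(d)m^{d+1}$.
\end{lemma}

\begin{proof}
Let $K^0$ vanish on the edges of direction $1$, and let its value on the edge
of direction $j\neq1$ based at $x$ be $\sum_{s<x_1}q_{1j}(s,x_2,\dots,x_d)$.
Then $|K^0|\leq m$. As $q$ is closed, $q-\rot K^0$ is the restriction of $q$
to $\{x_1=1\}$, extended independently of $x_1$. If $L\leq10m$, we repeat this
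construction in the other directions and get $K$ with $|K|\leq dm$.

Let $L>10m$. If the support of $q$ touches the boundary of $\Lambda$, we may
assume by symmetry that it touches $\{x_1=L\}$. It then avoids $\{x_1=1\}$,
and $K=K^0$ is supported in its bounding box $Q$. Otherwise again
$\rot K^0=q$. Let $b<L$ be the largest first coordinate in $Q$. On all slices
$\{x_1=s\}$, $s>b$, the form $K^0$ is the same. It has zero curl and
$\ell^1$-norm at most $m$, and is supported in the projection $Q'$ of $Q$.
Since $d-1\geq2$, the complement of $Q'$ in the slice is connected. Hence this
form is the gradient of an integer function $u$ with $|u|\leq m$ that vanishes
off $Q'$. Take $K=K^0-\nabla(u\mathbf{1}_{\{x_1>b\}})$.
\end{proof}

We fix such a form $K(q)$ in a way that $K(-q)=-K(q)$, and extend the map
$q\mapsto K(q)$ to all closed $q$ by summing over the $1$-connected
components.

For $x\in\Lambda$ and $\rho>0$, let $Q_\rho(x)=\{z\in\Lambda:|z-x|\leq\rho\}$,
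and let $\|t\|_{x,\rho}$ be the norm of the restriction of $t\in\R^\Ed$ to the
edges based in $Q_\rho(x)$. Suppose that $\rot\xi=0$ on the faces based in
$Q_{\rho+1}(x)$, and that $\xi\perp\nabla\mathbf{1}_z$ for all
$z\in Q_\rho(x)$. Then, with $C_0=C_0(d)$,
\begin{equation}\label{harm}
\|\xi\|_{x,\vartheta\rho}\leq C_0\vartheta^{d/2}\|\xi\|_{x,\rho+1},
\qquad 1/\rho\leq\vartheta\leq1/2 .
\end{equation}
Indeed, $\xi$ is locally the gradient of a function harmonic in $Q_\rho(x)$
for the graph Laplacian of $\Lambda$. If $\rho\geq L$, this function is
constant. If not, its even reflection in the boundary of $\Lambda$ is harmonic
in a cube of $\Z^d$ of radius $\rho$, and (\ref{harm}) follows from the mean
value inequality for the components of its gradient.

Finally, the expansion in the cosine eigenfunctions of this Laplacian gives
\begin{equation}\label{res}
(\varphi_x-\varphi_{x'})^2\leq
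2^dL^{2-d}\sum_{k\in\{0,\dots,L-1\}^d\setminus\{0\}}\|k\|^{-2}\,
\|\nabla\varphi\|^2\leq C_1\|\nabla\varphi\|^2
\end{equation}
for all $\varphi\in\R^\Lambda$, where $C_1=C_1(d)$ is finite because
$d\geq3$.

\subsection{Convex actions}

\begin{definition}
By $\mathcal{A}(\eta,r)$ we denote the set of even functions
$S\in C^2(\R^\Ed)$ such that $\|D^2S(t)-I\|\leq\eta$ for all $t$, and
$\partial_e\partial_{e'}S\equiv0$ whenever $\dist(e,e')>r$.
\end{definition}

We use two classical facts, see \cite{Pre,BL}.

\begin{proposition}\label{PBL}
(i) Marginals of log-concave functions are log-concave.

(ii) Let a probability measure on a convex subset of a Euclidean space have
density $e^{-F}$, where $D^2F\geq\lambda I$, $\lambda>0$. Then the variance of
$\langle a,\cdot\rangle$ is at most $\|a\|^2/\lambda$.
\end{proposition}

\section{The model and main result}\label{S3}

\subsection{Description of the model}

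Given real couplings $J=(J_e)$ on the edges of $\Z^d$, we set
$V_e(t)=J_e(1-\cos t)$. By $\langle\cdot\rangle_{\Lambda,J}$ we denote the
expectation with respect to the measure
\[
\frac1{Z_J}\exp\Big(-\beta\sum_{e\in\Ed}V_e\big((\nabla\theta)_e\big)\Big)
\prod_{x\in\Lambda}d\theta_x,\qquad\theta\in(\R/2\pi\Z)^\Lambda .
\]
Gibbs measures on $\Z^d$ are the solutions of the corresponding
Dobrushin--Lanford--Ruelle (DLR) equations, see \cite{Geo}. The couplings are
random, with law $\mathbb{P}$ and expectation $\mathbb{E}$. We impose the
following condition, with parameters $\delta,p\in(0,1)$ and $A\geq2$.

\begin{assumption}[J]
The variables $J_e$ are independent, and for every edge $e$
\[
\mathbb{P}(|J_e-1|>\delta)\leq p,\qquad
\mathbb{P}(|J_e|>An)\leq p^{n+1},\quad n\geq1 .
\]
\end{assumption}

An edge is called \emph{regular} if $|J_e-1|\leq\delta$. We put $n_e=0$ for
regular edges and $n_e=\max\{1,\lceil|J_e|/A\rceil\}$ for irregular ones.
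Then $|J_e|\leq An_e$ for irregular $e$, and
\begin{equation}\label{tail}
\mathbb{P}(n_e\geq n)\leq p^n,\qquad n\geq1 .
\end{equation}

\subsection{Main result}

The magnetization of a configuration on $\Z^d$ is
\[
\mathcal{M}(\theta)=\lim_{n\to\infty}(2n+1)^{-d}\sum_{|x|\leq n}e^{i\theta_x},
\]
provided the limit exists.

\begin{theorem}\label{main}
Let $d\geq3$, $\varepsilon\in(0,1]$ and $A\geq2$. There exist positive
$\delta=\delta(d,\varepsilon)$, $\beta_0=\beta_0(d,\varepsilon,A)$ and
$C_*=C_*(d)$ such that the following holds under Assumption (J) for all
$\beta\geq\beta_0$.
\begin{enumerate}
\item[(i)] For every cube $\Lambda$ and all $x,x'\in\Lambda$,
\[
\mathbb{E}\langle\cos(\theta_x-\theta_{x'})\rangle_{\Lambda,J}\geq
\mu:=1-C_*/\beta-p\beta^{1+\varepsilon}.
\]
\item[(ii)] If $\mu>0$ and $\mathbb{P}$ is translation invariant, then for
almost every $J$ there is an extremal Gibbs measure under which $\mathcal{M}$
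is almost surely a constant of modulus at least $\sqrt\mu$. Its rotations form
a circle of distinct extremal Gibbs measures.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For $d\geq3$ there exist $\beta_*,c>0$, depending on $d$ only, such that (i)
and (ii) hold with $\mu=1/2$ in each of the following cases.
\begin{enumerate}
\item[(a)] The $J_e$ are independent and equal to $-1$ with probability $p$
and to $1$ otherwise, $\beta_*\leq\beta\leq p^{-1+\varepsilon}$, and
$p\leq p_0(d,\varepsilon)$. Here $\varepsilon\in(0,1)$ is arbitrary.
\item[(b)] The $J_e$ are independent Gaussian variables with mean $1$ and
variance $\sigma^2$, and $\beta_*\leq\beta\leq\frac12\exp(c/\sigma^2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $A=2$ and $\beta_*=\max\{\beta_0(d,1,2),4C_*\}$. Theorem \ref{main} with
$\varepsilon=1$ covers $\beta_*\leq\beta\leq\frac12p^{-1/2}$. In case (b),
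Assumption (J) holds with $p=\exp(-\delta^2/2\sigma^2)$, since we will have
$\delta\leq1/8$. In case (a) it holds for every $\delta$. For small $p$, the
remaining values of $\beta$ exceed $\beta_0(d,\varepsilon,2)$ and satisfy
$p\beta^{1+\varepsilon}\leq p^{\varepsilon^2}\leq1/4$.
\end{proof}

In case (a), the Gibbs measure is unique for small $\beta$ by Dobrushin's
criterion \cite{Geo}. Thus the model undergoes a phase transition.

\subsection{The existence of magnetized Gibbs measures}

Here we deduce (ii) from (i). Sample $J$, then sample $\theta$ in $\Lambda$,
set $\theta=0$ outside $\Lambda$, and shift a uniformly chosen site of
$\Lambda$ to the origin. The laws of the pair $(J,\theta)$ so obtained have
first marginal $\mathbb{P}$ and are tight. Any accumulation point $\mathbb{Q}$,
as $L\to\infty$, is translation invariant. The DLR kernels are local and
continuous in $(J,\theta)$, so $\mathbb{Q}(\cdot|J)$ is a Gibbs measure for
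almost every $J$. By (i), the $\mathbb{Q}$-expectation of
$\cos(\theta_x-\theta_{x'})$ is at least $\mu$ for all $x,x'$.

By the ergodic theorem, $\mathcal{M}$ exists $\mathbb{Q}$-almost surely and
$\int|\mathcal{M}|^2d\mathbb{Q}\geq\mu$. Hence
$\mathbb{Q}(|\mathcal{M}|^2\geq\mu)>0$. Since $\mathcal{M}$ is tail
measurable, the extremal decomposition of $\mathbb{Q}(\cdot|J)$, see
\cite[Chapter 7]{Geo}, provides the required measure for all $J$ in a set of
positive probability. It then exists for all $J$ in the union of the
translates of this set, which has probability one by ergodicity.

\section{Proof of the main result}\label{S4}

From now on we fix $\alpha=d/(1+\varepsilon/6)\in(2,d)$, and then
$\vartheta\in(0,1/2]$ and $\delta\in(0,1/8]$ such that
\begin{equation}\label{delta}
C_0\vartheta^{d/2}+4\delta\leq(\vartheta/2)^{\alpha/2},
\end{equation}
where $C_0$ is as in (\ref{harm}). Constants $C,c_1,c_2$ depend only on
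$d,\varepsilon,A$, and $\beta$ is always large in terms of these parameters.
We may assume that $p\beta^{1+\varepsilon}\leq2$, since otherwise (i) is
trivial.

\subsection{Disintegration over the defects}

For each edge we define
\[
\Phi_e(t)=\begin{cases}
(1+\delta)t^2/2+\cos t,& e\text{ regular},\\
(1+|J_e|)t^2/2,& e\text{ irregular}.
\end{cases}
\]
Let $\Phi_e^*$ be the Legendre transform of $\Phi_e$, and set
\[
b_e(t,y)=\Phi_e(t)+\Phi_e^*(y)-ty,\quad
z_e(t)=\int_\R e^{-\beta b_e(t,y)}dy,\quad
Y_e=\Phi_e'([-\pi,\pi]).
\]
We have $b_e(t,\Phi_e'(a))=\int_a^t(t-s)\Phi_e''(s)ds\geq\delta(t-a)^2/2$.
This quantity does not change if $t$ and $a$ are both increased by $2\pi$,
while $\Phi_e'(a)$ increases by the length of $Y_e$. Therefore the even
function $z_e$ is $2\pi$-periodic, and
\begin{equation}\label{lift}
e^{-\beta V_e(\theta)}=\sum_{t\in\theta+2\pi\Z}\int_{Y_e}
\exp\Big(-\beta\big[\widetilde U_e(t)-ty+\Phi_e^*(y)\big]\Big)dy,
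\end{equation}
where $\widetilde U_e=V_e+\Phi_e+\beta^{-1}\log z_e$.

For irregular $e$, the function $z_e$ is constant. For regular $e$, the
function $b_e(t,\cdot)$ has its zero minimum at $\Phi_e'(t)$, second
derivative in $[1/3,1/\delta]$ and bounded third derivative. Thus
$z_e\geq(2\pi\delta/\beta)^{1/2}$. Moreover, by Laplace's method
\[
\beta^{-1}(\log z_e)''(t)=\beta\Var(y)-\Phi_e''(t)\to0,\qquad\beta\to\infty,
\]
uniformly in $t$, where $y$ has density $e^{-\beta b_e(t,y)}/z_e(t)$. It
follows that
\begin{equation}\label{Ut}
\widetilde U_e''\in[1-\delta,1+3\delta]\ \ (e\text{ regular}),\qquad
\widetilde U_e''\in[1,1+2An_e]\ \ (e\text{ irregular}).
\end{equation}

We insert (\ref{lift}) for each $e\in\Ed$ into the Gibbs weight. This
introduces variables $t_e$ and $y_e$, and $q=\rot t/2\pi$ is a closed integer
form, which describes the vortices. A regular edge is called \emph{calm} if
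$y_e\in Y^0:=\Phi_e'([-\sqrt\delta,\sqrt\delta])$, and \emph{excited}
otherwise. The \emph{defect configuration} $D$ is the function on cells that
equals $|q_f|$ on a face $f$, $0$ on calm edges, $1$ on excited edges and
$n_e$ on irregular ones. We regard $D$ as a multiset of cells and call the
cardinality of a multiset its \emph{mass}.

Given $J$ and $D$, let $\psi_e(t)$ be the integral in (\ref{lift}) restricted
to $Y^0$, $Y_e\setminus Y^0$ or $Y_e$, for calm, excited or irregular $e$,
respectively. For calm $e$, write $\psi_e=e^{-\beta U_e}$. Then $U_e$ is even
and $U_e''=\widetilde U_e''-\beta\Var(y|y\in Y^0)$. On $Y^0$ we have
$(\Phi_e^*)''\geq1/2\delta$. Furthermore, $\psi_e(0)$ is the probability that
$y\in Y^0$ for $t=0$, which tends to $1$. By Proposition \ref{PBL}(ii) we get
\begin{equation}\label{U}
|U_e''-1|\leq3\delta,\qquad 0\leq\beta U_e(0)\leq\log2 .
\end{equation}
Next, there exists $c_1\in(0,1/8]$ such that
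\begin{equation}\label{psi}
\psi_e(t)\leq e^{-2c_1\beta t^2}\times\begin{cases}
1,& e\text{ calm},\\
e^{-2c_1\beta},& e\text{ excited},\\
e^{7A\beta n_e},& e\text{ irregular}.
\end{cases}
\end{equation}
The first case follows from (\ref{U}). In the second one,
$\psi_e\leq C\sqrt\beta e^{-\beta F}$ with
\[
F(t)=\tfrac12(1-\cos t)+\tfrac\delta2
\dist\big(t,\{a:\sqrt\delta\leq|a|\leq\pi\}\big)^2 ,
\]
and $F$ is continuous, strictly positive and of quadratic growth. In the
third case, the Gaussian tail bound gives
$\beta^{-1}\log\psi_e(t)\leq2|J_e|-\frac12\dist(t,[-\pi,\pi])^2
\leq2|J_e|+\pi^2/2-t^2/4$.

Each $t$ is uniquely written as $t=g+2\pi K(q)$ with $g=\nabla\varphi\in\G$,
and $\theta_x-\theta_{x'}=\varphi_x-\varphi_{x'}$ modulo $2\pi$. Let $O(g)$
stand for $1$ or for $\cos(\varphi_x-\varphi_{x'})$, and set
\begin{equation}\label{w}
w_J(D;O)=\sum_q\int_\G O(g)\prod_{e\in\Ed}\psi_e\big(g_e+2\pi K_e(q)\big)dg,
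\end{equation}
where the sum is over the closed $q$ with $|q_f|=D(f)$ for all $f\in\Fa$. By
(\ref{lift}),
\begin{equation}\label{dis}
\sum_Dw_J(D;O)=c_\Lambda Z_J\langle O\rangle_{\Lambda,J},
\end{equation}
with $c_\Lambda$ independent of $J$ and $O$. The law of the defect
configuration is thus $P_J(D)=w_J(D;1)/c_\Lambda Z_J$. Below we consider only
those $D$ for which $P_J(D)>0$.

\subsection{Proof of Theorem \ref{main}}

Let $m_0=m_0(d,\varepsilon,A)$ be the integer chosen in Lemma \ref{count}
below. We set $m_k=2^km_0$, $r_{-1}=1$ and
\begin{equation}\label{scales}
R_0=\beta^{(1+\varepsilon/3)/d},\qquad r_k=m_kR_k,\qquad
R_{k+1}=\beta m_{k+1}^{d+4}r_k,\qquad k\geq0 .
\end{equation}
For large $\beta$ and all $k\geq0$, we then have
\begin{equation}\label{sep}
R_k\geq200(m_k+r_{k-1}),\qquad\log(2R_k)\leq(d+7)(k+1)^2\log\beta .
\end{equation}
Put $D_0=D$. The $R_k$-connected components of $D_k$ of mass at most $m_k$
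are called \emph{clusters of level $k$}, and $D_{k+1}$ is what remains of
$D_k$ after their removal. In this way $D$ is split into finitely many
clusters. A cluster of level $k$ has diameter at most $(m_k-1)R_k$, and its
distance from every other cluster of level at least $k$ exceeds $R_k$. For a
cluster $\Gamma$ of level $k$, we set
\[
I_\Gamma=\{x\in\Lambda:\dist(x,\Gamma)\leq R_k/4\}.
\]
A site is \emph{covered} if it belongs to some $I_\Gamma$. The theorem follows
from the next two statements.

\begin{lemma}\label{order}
If $x$ and $x'$ are not covered, then for $O=\cos(\varphi_x-\varphi_{x'})$
\[
w_J(D;O)\geq(1-C_1/\beta)\,w_J(D;1).
\]
\end{lemma}

\begin{lemma}\label{cover}
For each $x\in\Lambda$, we have
$\mathbb{E}P_J(x\text{ is covered})\leq1/\beta+p\beta^{1+\varepsilon}/4$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Only (i) remains to be proved. In (\ref{dis}), we use Lemma \ref{order} if
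neither $x$ nor $x'$ is covered, and the bound $O\geq-1$ otherwise. By Lemma
\ref{cover}, this gives (i) with $C_*=C_1+4$.
\end{proof}

\subsection{Proof of Lemma \ref{order}}

We first rewrite (\ref{w}) in terms of clusters. A \emph{state} of a cluster
$\Gamma$ is a pair $s_\Gamma=(q_\Gamma,y_\Gamma)$. Here $q_\Gamma$ is a closed
form with $|q_\Gamma|=\Gamma$ on the faces, and $y_\Gamma\in\R^\Ed$ is
supported on the edges of $\Gamma$, with values in $Y_e\setminus Y^0$ on
excited edges and in $Y_e$ on irregular ones. Let $\nu_\Gamma$ be the product
of the counting measure in $q_\Gamma$ and the measures
$e^{-\beta\Phi_e^*(y_e)}dy_e$. It is invariant under
$s_\Gamma\mapsto-s_\Gamma$. Set
\begin{gather}
S_{-1}(t)=\sum_{e\text{ calm}}U_e(t_e)+\sum_{e\text{ excited}}\widetilde U_e(t_e)
+\sum_{e\text{ irregular}}t_e^2/2,\label{S0}\\
X_\Gamma(t;s_\Gamma)=\sum_{e\in\Gamma\text{ irregular}}
\big(\widetilde U_e(t_e)-t_e^2/2\big)-\langle y_\Gamma,t\rangle,\notag
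\end{gather}
where each edge is counted once. By (\ref{Ut}) and (\ref{U}), we have
$S_{-1}\in\mathcal{A}(3\delta,1)$, and $X_\Gamma$ is convex. The condition
that $q$ be closed splits over the clusters. Hence the formula
\begin{equation}\label{wk}
\begin{split}
w_J(D;O)&=a_k\int\prod\nu_\Gamma(ds_\Gamma)\int_\G O(g)
\exp\Big(-\beta\Big[S_k(\tau)+\sum X_\Gamma(\tau;s_\Gamma)\Big]\Big)dg,\\
\tau&=g+2\pi\sum K(q_\Gamma),
\end{split}
\end{equation}
in which $\Gamma$ runs over the clusters of level greater than $k$, holds for
$k=-1$ with $a_{-1}=1$. We will extend it to all $k$.

For a cluster $\Gamma$ of level $k$, we define
\[
\G_\Gamma=\operatorname{span}\{\nabla\mathbf{1}_x:x\in I_\Gamma\},\qquad
\Hs_\Gamma=\operatorname{span}\{\rot^*\mathbf{1}_f:f\text{ based in }I_\Gamma\}.
\]
These two spaces are orthogonal. Their elements, as well as $K(q_\Gamma)$, are
supported in the set $B_\Gamma$ of edges within distance $R_k/4+1$ of
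$\Gamma$. Given a family $\mathcal{C}$ of clusters of level $k$, let
$\G_{\mathcal C}$ and $\Hs_{\mathcal C}$ be the sums of these spaces over
$\Gamma\in\mathcal{C}$, and let $\Pi$ be the orthogonal projection onto
$(\G_{\mathcal C}\oplus\Hs_{\mathcal C})^\perp$. For an action $S$ and
$s=(s_\Gamma)_{\Gamma\in\mathcal C}$, we set
\begin{gather}
e^{-\beta W_s(t)}=\int_{\G_{\mathcal C}}
\exp\Big(-\beta\Big[S(\tau)+\sum_{\Gamma\in\mathcal C}X_\Gamma(\tau;s_\Gamma)\Big]\Big)dg,
\quad\tau=t+g+2\pi\sum_{\Gamma\in\mathcal C}K(q_\Gamma),\label{Ws}\\
e^{-\beta W(t)}=\int e^{-\beta W_s(t)}\prod_{\Gamma\in\mathcal C}\nu_\Gamma(ds_\Gamma),
\qquad(\mathcal{R}_{\mathcal C}S)(t)=W(\Pi t)+\tfrac12\|t-\Pi t\|^2.\label{R}
\end{gather}
The function $W$ is invariant under translations by $\G_{\mathcal C}$.
Therefore, with $a=(\beta/2\pi)^{\dim\G_{\mathcal C}/2}$,
\begin{equation}\label{same}
e^{-\beta W(t)}=a\int_{\G_{\mathcal C}}e^{-\beta(\mathcal{R}_{\mathcal C}S)(t+g)}dg
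\qquad\text{for all }t\perp\Hs_{\mathcal C}.
\end{equation}
The key fact, proved in Section \ref{S5}, is the following.

\begin{lemma}\label{step}
Let $S\in\mathcal{A}(\eta,r_{k-1})$ with $\eta\leq4\delta$, and let
$\mathcal{C}$ be a family of clusters of level $k$. Then
$\mathcal{R}_{\mathcal C}S\in\mathcal{A}(\eta+2^{-k-1}\delta,r_k)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{order}]
Assume that (\ref{wk}) holds for $k-1$, and let $\mathcal{C}$ consist of all
clusters of level $k$. Write $g=g'+g''$ with $g''\in\G_{\mathcal C}$ and
$g'\in\G\ominus\G_{\mathcal C}$. Since $x$ and $x'$ are not covered, $O$ does
not depend on $g''$. The clusters of higher level lie at distance greater than
$R_k$ from those in $\mathcal{C}$. Hence their terms $X_\Gamma(\tau;s_\Gamma)$
depend neither on $g''$ nor on the states of the clusters in $\mathcal{C}$.
For the same reason, the form $t=g'+2\pi\sum K(q_\Gamma)$, with the sum over
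the clusters of higher level, is orthogonal to $\Hs_{\mathcal C}$. We
integrate over $g''$ and over the states of the clusters in $\mathcal{C}$, and
then apply (\ref{same}). This yields (\ref{wk}) with
$S_k=\mathcal{R}_{\mathcal C}S_{k-1}$. By Lemma \ref{step} and induction,
$S_k\in\mathcal{A}((4-2^{-k-1})\delta,r_k)$.

For large $k$ no clusters remain. Then $w_J(D;O)/w_J(D;1)$ is the expectation
of $O$ for the even density on $\G$ proportional to $e^{-\beta S_k}$, where
$D^2S_k\geq I/2$. By Proposition \ref{PBL}(ii) and (\ref{res}), the second
moment of $\varphi_x-\varphi_{x'}$ is at most $2C_1/\beta$. It remains to use
$\cos u\geq1-u^2/2$.
\end{proof}

\subsection{Proof of Lemma \ref{cover}}

A cluster $\Gamma$ is called \emph{outer} if $\dist(\Gamma,\Gamma')>R_{k'}/3$
for every other cluster $\Gamma'$, where $k'$ is the level of $\Gamma'$. This
can fail only for $\Gamma'$ of higher level than $\Gamma$. Set
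$\gamma=c_1/(44Ad)$. We begin with a Peierls estimate.

\begin{lemma}\label{peierls}
Fix $J$ and a multiset $\Gamma$ of mass $m$ whose irregular edges have total
mass $n\leq\gamma m$. Then, for some $c_2>0$,
\[
P_J(\Gamma\text{ is an outer cluster of }D)\leq e^{-c_2\beta m}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be an outer cluster of $D$. Let $J'$ be obtained from $J$ by
setting the couplings on the irregular edges of $\Gamma$ equal to $1$. Then
$D'=D-\Gamma$ is a defect configuration for $J'$. Let $\Ed_\Gamma$ consist of
the edges of $\Gamma$ and the sides of its faces, so that
$|\Ed_\Gamma|\leq4m$. All these edges are calm for $(J',D')$. We denote their
potentials by $U_e^\circ$.

We repeat the integrations from the proof of Lemma \ref{order} for all
clusters $\Gamma'\neq\Gamma$ of $D$, starting from the action (\ref{S0}) of the
pair $(J',D')$. This can be done both in $w_{J'}(D';1)$ and in $w_J(D;1)$.
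Indeed, for fixed $q_\Gamma$, the latter differs from the former by the shift
$2\pi K(q_\Gamma)$ in $\tau$ and by the factor
$\prod_{e\in\Ed_\Gamma}\psi_e(\tau_e)e^{\beta U_e^\circ(\tau_e)}$. Since
$\Gamma$ is outer, the shift is orthogonal to each $\Hs_{\Gamma'}$, and
$\Ed_\Gamma$ is disjoint from each $B_{\Gamma'}$. The last property also shows
that the terms $U_e^\circ(t_e)$, $e\in\Ed_\Gamma$, pass through (\ref{Ws}) and
(\ref{R}) unchanged. We obtain, with the same constant $a>0$,
\begin{align*}
w_{J'}(D';1)&=a\int_\G e^{-\beta S(g)}\prod_{e\in\Ed_\Gamma}e^{-\beta U^\circ_e(g_e)}dg,\\
w_J(D;1)&=a\sum_{q_\Gamma}\int_\G e^{-\beta S(\tau)}
\prod_{e\in\Ed_\Gamma}\psi_e(\tau_e)dg,\qquad\tau=g+2\pi K(q_\Gamma).
\end{align*}
Here $S$ is an even function of the variables off $\Ed_\Gamma$, with Hessian at
least $I/2$ in these variables.

For a face $f$ of $\Gamma$, the sum of $\tau_e^2$ over its four sides is at
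least $\pi^2q_f^2$. Each edge is a side of at most $2(d-1)$ faces, so
$\sum_{e\in\Ed_\Gamma}\tau_e^2\geq\|q_\Gamma\|_1/d$. By (\ref{psi}) it follows
that
\[
\prod_{e\in\Ed_\Gamma}\psi_e(\tau_e)\leq
\exp\Big(7A\beta n-\frac{c_1}d\beta(m-n)-c_1\beta\sum_{e\in\Ed_\Gamma}\tau_e^2\Big).
\]
Put $\widehat S(t)=S(t)+c_1\sum_{e\in\Ed_\Gamma}t_e^2$. The function
$\widehat Z(t)=\int_\G e^{-\beta\widehat S(t+g)}dg$ is even and, by Proposition
\ref{PBL}(i), log-concave. Hence $\widehat Z(t)\leq\widehat Z(0)$ for all
$t\in\R^\Ed$. Under the density $e^{-\beta\widehat S}/\widehat Z(0)$ on $\G$,
each $g_e$ has second moment at most $1/(2c_1\beta)$, by Proposition
\ref{PBL}(ii). By (\ref{U}), $\beta U_e^\circ(t)\leq\log2+\beta t^2$. Jensen's
inequality then gives $w_{J'}(D';1)\geq ae^{-Cm}\widehat Z(0)$. As there are at
most $2^m$ forms $q_\Gamma$, we arrive at
\[
w_J(D;1)\leq\exp\Big(Cm+7A\beta n-\frac{c_1}d\beta(m-n)\Big)w_{J'}(D';1).
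\]
The map $D\mapsto D'$ is injective, and $Z_{J'}\leq e^{4A\beta n}Z_J$. We sum
over $D$ and use (\ref{dis}). The probability in question is thus at most
\[
\exp\Big(Cm+11A\beta n-\frac{c_1}d\beta(m-n)\Big)\leq
\exp\Big(Cm-\frac{c_1}{2d}\beta m\Big),
\]
which proves the claim for large $\beta$.
\end{proof}

Let $\mathcal{N}_x(m)$ be the set of all multisets $\Gamma$ of mass $m$ that
occur, for some $J$ and $D$, as a cluster of some level $k$ with
$\dist(x,\Gamma)\leq R_k$.

\begin{lemma}\label{count}
The integer $m_0$ can be chosen so that the following holds for large $\beta$
and all $1\leq n\leq m$. The number of multisets of mass $n$ contained in at
least one $\Gamma\in\mathcal{N}_x(m)$ does not exceed
$\beta^{\varepsilon\gamma m/3}R_0^{dn}$.
\end{lemma}

\begin{proof}
Let $\Gamma\in\mathcal{N}_x(m)$ have level $k$. For $j<k$, it is a union of
$R_j$-connected components of $D_j$ that were not removed at step $j$. Each of
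them has mass greater than $m_j$, so there are at most $m/m_j$ of them. Regard
$\Gamma$ as a set of $m$ points, take its minimal spanning tree and attach $x$
by a link of length at most $R_k$. We get a tree with $m$ links. None of them
is longer than $R_k$, and at most $m/m_j$ are longer than $R_j$, $j<k$.

Go around this tree starting from $x$, passing each link twice. By
(\ref{sep}), the product of the numbers $1+\ell/R_0$ over the lengths $\ell$ of
all steps is at most
\[
4^m\prod_{j\geq0}(2R_{j+1})^{2m/m_j}\leq T:=4^m\beta^{C(d)m/m_0}.
\]
List the points of a multiset of mass $n$ contained in $\Gamma$ in the order of
their first visit. Let $u_1,\dots,u_n\in\Z^d$ be the successive increments,
starting from $x$. Since $1+a+b\leq(1+a)(1+b)$ for $a,b\geq0$, we have
$\prod_i(1+|u_i|/R_0)\leq T$. The number of such sequences is at most
\[
T^{d+1}\Big(\sum_{u\in\Z^d}(1+|u|/R_0)^{-d-1}\Big)^n\leq T^{d+1}(CR_0^d)^n .
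\]
At most $d^2$ cells are based at any site. It therefore suffices to take
$m_0\geq4(d+1)C(d)/\varepsilon\gamma$, and then $\beta$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cover}]
If $x$ is covered, then $\dist(x,\Gamma)\leq R_k$ for some cluster $\Gamma$ of
some level $k$. Choose such a cluster with the largest $k$. It is outer.
Indeed, otherwise there would be a cluster $\Gamma'$ of level $k'>k$ with
\[
\dist(x,\Gamma')\leq R_k+(m_k-1)R_k+R_{k'}/3\leq R_{k'} .
\]
Let $m$ be the mass of $\Gamma$, and let $n$ be the mass of its irregular
edges. Recall that $R_0^d=\beta^{1+\varepsilon/3}$. By Lemma \ref{count},
$|\mathcal{N}_x(m)|\leq\beta^{2m}$. By Lemma \ref{peierls}, the case
$n\leq\gamma m$ thus has $P_J$-probability at most
$\sum_{m\geq1}\beta^{2m}e^{-c_2\beta m}\leq1/\beta$, for every $J$.

If $n>\gamma m$, then one of the multisets counted in Lemma \ref{count}
consists of edges $e$ with multiplicities $n_e$. This is an event for $J$
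alone. For a given multiset, its probability is at most $p^n$ by (\ref{tail}).
The total contribution of this case is at most
\[
\sum_{n\geq1}\sum_{n\leq m<n/\gamma}\beta^{\varepsilon\gamma m/3}(R_0^dp)^n
\leq\frac1\gamma\sum_{n\geq1}n\big(p\beta^{1+2\varepsilon/3}\big)^n
\leq\frac14p\beta^{1+\varepsilon},
\]
where we have used that $p\beta^{1+\varepsilon}\leq2$ and $\beta$ is large.
\end{proof}

\section{Restoration of convexity}\label{S5}

In this section, $S$ and $k$ are as in Lemma \ref{step}, and we write
$r=r_{k-1}$, $R=R_k$, $m=m_k$. All the actions have bounded continuous
Hessians and are uniformly convex in the integration variables, and the
states range over bounded sets. Hence $W_s$ and $W$ are of class $C^2$ and may
be differentiated under the integral sign.

\subsection{Proof of Lemma \ref{step}}

By $W_{\Gamma,s}$ we denote the function (\ref{Ws}) for
$\mathcal{C}=\{\Gamma\}$. The next statement says that a harmonic
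perturbation of the field can hardly distinguish the states of $\Gamma$.

\begin{lemma}\label{osc}
Let $\Gamma$ be a cluster of level $k$, and let
$h\perp\G_\Gamma\oplus\Hs_\Gamma$. Then $|h_e|\leq C(r/R)^{\alpha/2}\|h\|$ for
each edge $e$ of $\Gamma$. Moreover, for all $t\in\R^\Ed$ and all states
$s,s'$ of $\Gamma$,
\[
|\partial_hW_{\Gamma,s}(t)-\partial_hW_{\Gamma,s'}(t)|\leq
Cm^{d+3}(r/R)^{\alpha/2}\|h\| .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{step}]
We have $W_{-s}(-t)=W_s(t)$, so $W$ and $\mathcal{R}_{\mathcal C}S$ are even.
Let $B_\Gamma^+$ be the set of edges within distance $r$ of $B_\Gamma$. By
(\ref{sep}), the sets $B_\Gamma^+$, $\Gamma\in\mathcal{C}$, are disjoint and
have diameter at most $mR=r_k$. The mixed derivatives of $S$ vanish beyond
distance $r$. Hence, for forms $v_\Gamma$ supported in $B_\Gamma$,
\[
S\Big(t+\sum_\Gamma v_\Gamma\Big)=S(t)+\sum_\Gamma\big[S(t+v_\Gamma)-S(t)\big],
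\]
and each bracket depends on $t$ only through its restriction to $B_\Gamma^+$.
Consequently,
\begin{equation}\label{split}
W_s=S+\sum_{\Gamma\in\mathcal C}(W_{\Gamma,s_\Gamma}-S),
\end{equation}
where the term indexed by $\Gamma$ depends only on the variables in
$B_\Gamma^+$. The function $W$ then has a decomposition of the same form. The
projection $\Pi$ preserves each $\R^{B_\Gamma}$ and is the identity on the
other coordinates. Thus $\partial_e\partial_{e'}\mathcal{R}_{\mathcal C}S$
vanishes unless $\dist(e,e')\leq r$ or both edges lie in one $B_\Gamma^+$. In
particular, it vanishes if $\dist(e,e')>r_k$.

In view of (\ref{R}), it remains to estimate $\partial_h^2W$ for $h=\Pi h$. We
have
\begin{equation}\label{hess}
\partial_h^2W(t)=\mathbf{E}\,\partial_h^2W_s(t)-\beta\Var\big(\partial_hW_s(t)\big),
\end{equation}
where $s$ has the law proportional to
$e^{-\beta W_s(t)}\prod\nu_\Gamma(ds_\Gamma)$. Let $h_\Gamma$ be the restriction
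of $h$ to $B_\Gamma^+$. It is orthogonal to $\G_\Gamma\oplus\Hs_\Gamma$, and
$\sum\|h_\Gamma\|^2\leq\|h\|^2$.

Replace $t$ by $t+\sigma h$ in (\ref{Ws}). Since $h\perp\G_{\mathcal C}$, the
expression in square brackets remains convex in $(\sigma,g)$ after subtraction
of $(1-\eta)\sigma^2\|h\|^2/2$. Proposition \ref{PBL}(i) then gives the lower
bound in
\begin{equation}\label{hs}
(1-\eta)\|h\|^2\leq\partial_h^2W_s\leq\big(1+\eta+Cm(r/R)^\alpha\big)\|h\|^2 .
\end{equation}
To get the upper bound, we differentiate (\ref{Ws}) twice and drop the
variance term. By (\ref{Ut}), this gives
$(1+\eta)\|h\|^2+2A\sum_\Gamma\sum_{e\in\Gamma}n_eh_e^2$, with each edge
counted once. We then apply the first claim of Lemma \ref{osc} to each
$h_\Gamma$.

By (\ref{split}), the states $s_\Gamma$ in (\ref{hess}) are independent, and
the variance is a sum over $\Gamma$. The second claim of Lemma \ref{osc},
applied to $h_\Gamma$, shows that this variance is at most
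$Cm^{2d+6}(r/R)^\alpha\|h\|^2$. Together with (\ref{hs}), this yields
\[
\big|\partial_h^2W-\|h\|^2\big|\leq(\eta+\eta_k)\|h\|^2,\qquad
\eta_k=C\beta m_k^{2d+6}(r_{k-1}/R_k)^\alpha .
\]
By (\ref{scales}), we have
$\eta_0=Cm_0^{2d+6}\beta^{1-(1+\varepsilon/3)/(1+\varepsilon/6)}$, which tends
to zero as $\beta\to\infty$. For $k\geq1$, we have $\eta_k\leq C/(\beta m_k^2)$
because $\alpha>2$. Thus $\eta_k\leq2^{-k-1}\delta$ for all $k$ if $\beta$ is
large.
\end{proof}

\subsection{Proof of Lemma \ref{osc}}

Let $P$ be the orthogonal projection onto $\G_\Gamma$, and let $\Omega$ be the
set of edges within distance $10m$ of $\Gamma$. We start with a deterministic
estimate.

\begin{lemma}\label{decay}
Let $M(\sigma)$, $\sigma\geq0$, be a continuous family of matrices such that
$\|M-I\|\leq4\delta$ and $M_{ee'}=0$ for $\dist(e,e')>r$. Let
$h\perp\G_\Gamma\oplus\Hs_\Gamma$, and let $v$ solve $\dot v=-PMv$, $v(0)=h$.
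Then
\[
\|v(\sigma)\|_{x,r}\leq\omega:=C(r/R)^{\alpha/2}\|h\|
\]
for all $\sigma\geq0$, whenever $x$ is the base point of an edge in $\Omega$.
\end{lemma}

\begin{proof}
Since $v-h\in\G_\Gamma$ and $Ph=0$, the equation reads $\dot v=-v+\xi$, where
$\xi=h-Pj$ and $j=(M-I)v$. Hence
\[
v(\sigma)=e^{-\sigma}h+\int_0^\sigma e^{-(\sigma-\sigma')}\xi(\sigma')d\sigma'
\]
is an average of $h$ and of earlier values of $\xi$. As
$\|\xi\|\leq\|h\|+\|v\|/2$, both $\|v\|$ and $\|\xi\|$ are at most $2\|h\|$.
Set
\[
\Psi(\rho)=\max\Big\{\|h\|_{x,\rho},\ \sup_\sigma\|\xi(\sigma)\|_{x,\rho}\Big\},
\]
so that $\|v(\sigma)\|_{x,\rho}\leq\Psi(\rho)\leq2\|h\|$.

Let $r/\vartheta\leq\rho\leq R/10$. By (\ref{sep}),
$Q_{2\rho}(x)\subset I_\Gamma$. Let $P_\rho$ be the orthogonal projection onto
the span of $\nabla\mathbf{1}_z$, $z\in Q_\rho(x)$. We have
$\xi+j\perp\G_\Gamma$, and therefore
\[
\|P_\rho\xi\|=\|P_\rho j\|\leq\|j\|_{x,\rho+1}\leq
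4\delta\|v\|_{x,\rho+1+r}\leq4\delta\Psi(2\rho).
\]
We also have $\xi\perp\Hs_\Gamma$. Thus (\ref{harm}) applies to
$\xi-P_\rho\xi$, and $\|\xi-P_\rho\xi\|_{x,\rho+1}\leq\|\xi\|_{x,\rho+1}$. It
applies to $h$ as well. By (\ref{delta}) we conclude that
\[
\Psi(\vartheta\rho)\leq(C_0\vartheta^{d/2}+4\delta)\Psi(2\rho)\leq
(\vartheta/2)^{\alpha/2}\Psi(2\rho).
\]
Iterating this along the radii $r(2/\vartheta)^i\leq R/5$, we obtain
$\Psi(r)\leq C(r/R)^{\alpha/2}\|h\|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{osc}]
The first claim is Lemma \ref{decay} with $M=I$ and $\sigma=0$. To prove the
second one, write
$S(\tau)+X_\Gamma(\tau;s)=T(\tau)-\langle y_\Gamma,\tau\rangle$, where $T$ does
not depend on $s$. For arbitrary $K,y\in\R^\Omega$, define
\[
e^{-\beta F(t;K,y)}=\int_{\G_\Gamma}e^{-\beta[T(\tau)-\langle y,\tau\rangle]}dg,
\qquad\tau=t+g+K .
\]
Then $W_{\Gamma,s}(t)=F(t;2\pi K(q_\Gamma),y_\Gamma)$. If $\mathbf{E}_t$ denotes
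the expectation for the normalized integrand, then
\begin{equation}\label{der}
\frac{\partial F}{\partial K_e}=\mathbf{E}_t\,\partial_eT(\tau)-y_e,\qquad
\frac{\partial F}{\partial y_e}=-\mathbf{E}_t\,\tau_e .
\end{equation}

We compare $\mathbf{E}_t$ and $\mathbf{E}_{t+h}$ by means of the Langevin
equation
\[
d\tau=-P\big(DT(\tau)-y\big)d\sigma+\sqrt{2/\beta}\,d\mathsf{B},
\]
where $\mathsf{B}$ is a standard Brownian motion in $\G_\Gamma$. Let $\tau$ and
$\tau'$ be its solutions with the same $\mathsf{B}$, started at $t+K$ and
$t+h+K$. The drift is Lipschitz and $T$ is uniformly convex. Hence the
expectations of Lipschitz functions of $\tau(\sigma)$ and $\tau'(\sigma)$
converge to those under $\mathbf{E}_t$ and $\mathbf{E}_{t+h}$, respectively.
The difference $u=\tau'-\tau$ satisfies
\[
DT(\tau')-DT(\tau)=(M+M^1)u,\qquad\dot u=-P(M+M^1)u,\qquad u(0)=h .
\]
Here $M=\int_0^1D^2S(\tau+\lambda u)d\lambda$ is as in Lemma \ref{decay}. The
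matrix $M^1$ is diagonal and supported on the irregular edges of $\Gamma$,
with entries in $[0,2An_e]$.

For each realization of $\mathsf{B}$, let $v$ be as in Lemma \ref{decay} for
this $M$. Then $\|M^1v\|\leq2Am\omega$. The difference $\zeta=u-v$ lies in
$\G_\Gamma$, vanishes at $\sigma=0$ and satisfies
\[
\frac12\frac{d}{d\sigma}\|\zeta\|^2=-\langle\zeta,(M+M^1)\zeta+M^1v\rangle
\leq-\frac12\|\zeta\|^2+2Am\omega\|\zeta\| .
\]
Hence $\|\zeta\|\leq4Am\omega$ at all times. For an edge $e\in\Omega$ based at
$x$, we thus have $\|u\|_{x,r}\leq Cm\omega$, and therefore
\[
|u_e|+|((M+M^1)u)_e|\leq Cm^2\omega .
\]
We take expectations and let $\sigma\to\infty$. By (\ref{der}), all partial
derivatives of the function $(K,y)\mapsto F(t+h;K,y)-F(t;K,y)$ are bounded by
$Cm^2\omega$.

By Lemma \ref{fill} and the definition of $Y_e$, for each state the forms
$K(q_\Gamma)$ and $y_\Gamma$ are supported in $\Omega$ and have $\ell^1$-norm at
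most $Cm^{d+1}$. Integrating along the segment that joins the points $(K,y)$
corresponding to $s$ and $s'$, we get
\[
\big|(W_{\Gamma,s}-W_{\Gamma,s'})(t+h)-(W_{\Gamma,s}-W_{\Gamma,s'})(t)\big|
\leq Cm^{d+3}(r/R)^{\alpha/2}\|h\| .
\]
It remains to replace $h$ by $\lambda h$, divide by $\lambda$ and let
$\lambda\downarrow0$.
\end{proof}

\end{document}
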